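\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{{\rm X}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\renewcommand{\d}{{\rm d}}
\newcommand{\h}{{\sf h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\CAT}{{\sf CAT}}
\newcommand{\BE}{{\sf BE}}
\newcommand{\HS}{{\sf HS}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\Test}{{\rm Test}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[The optimal Zhang--Zhong--Zhu inequality]{The optimal Zhang--Zhong--Zhu inequality for harmonic maps from $\RCD(K,N)$ to $\CAT(\kappa)$ spaces}
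\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ be a harmonic map from an open subset of an $\RCD(K,N)$ space, $N\geq2$, to a $\CAT(\kappa)$ space. If $\kappa>0$, assume that $u$ is locally Lipschitz. We show that the operator norm of $\d u$ satisfies
\[
\tfrac12\Delta|\d u|^2\geq\tfrac N{N-1}\big|\d|\d u|\big|^2+K|\d u|^2-\kappa|\d u|^2\big(|\d u|_\HS^2-|\d u|^2\big),
\]
and we prove the corresponding inequality for every unitarily invariant norm of $\d u$. Equality is attained, so the constant $\frac N{N-1}$ and the curvature terms are optimal. A sharp Schwarz lemma and a sharp gap theorem follow. The proof approximates $u$ by fixed points of a barycentric averaging operator, linearizes these at almost every point, and then improves the resulting inequality by time changes of the source.
\end{abstract}

\maketitle

\section{Introduction}

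The formula of Eells and Sampson \cite{ES} writes the Laplacian of the energy density of a smooth harmonic map as the sum of a Hessian term, a Ricci term and a term involving the curvature of the target. In applications it is usually combined with three bounds: ${\rm Ric}\geq K$ on the source, ${\rm Sec}\leq\kappa$ on the target, and the refined Kato inequality
\[
|\nabla\d u|^2\geq\tfrac N{N-1}\big|\d|\d u|_\HS\big|^2,
\]
where $N$ is the dimension of the source (see \cite{SW,CGH}). We show that the resulting inequality holds, with no loss in any term, when both spaces are singular.

The variational theory for singular targets goes back to \cite{GS,KS,Jo}. Zhang and Zhu \cite{ZZ} proved Lipschitz regularity on Alexandrov sources. For smooth sources, Zhang, Zhong and Zhu \cite{ZZZ} found a Bochner inequality for the operator norm $|\d u|$. Gigli \cite[Theorem 1.1]{Gi} proved that harmonic maps from $\RCD(K,N)$ to $\CAT(0)$ spaces are locally Lipschitz and satisfy
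\begin{equation}\label{ZZZ}\tag{ZZZ}
\tfrac12\Delta|\d u|^2\geq K|\d u|^2.
\end{equation}
Independently, Mondino and Semola \cite{MS} obtained the Lipschitz bound and \eqref{ZZZ} with the additional term $|\d|\d u||^2$, which is also present in \cite{ZZZ}. Gennaioli \cite{Ge} has extended the regularity, and a variant of the inequality, to maps into small balls of $\CAT(\kappa)$ spaces. See \cite{ZZ26,HZZ} for the heat flow and \cite{HW} for a Lipschitz criterion without harmonicity. For the Hilbert--Schmidt norm and smooth sources, inequalities without gradient term are due to Freidin \cite{Fr} and Freidin--Zhang \cite{FZ}. As far as we know, the constant $\frac N{N-1}$ has not been reached for general $\CAT(0)$ targets in the literature, even with smooth source.

To state our result, let $n$ be the essential dimension of the source and let $\sigma=(\sigma_1\geq\dots\geq\sigma_n)$ be the singular values of $\d u$, so that $|\d u|=\sigma_1$ and $|\d u|_\HS=|\sigma|$. A norm $F$ on $\R^n$ is \emph{symmetric} if it is invariant under permutations and changes of sign of the coordinates. The unitarily invariant norms of $\d u$ are exactly the functions $F(\sigma)$. With $\partial F$ the subdifferential, put
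\[
\cR_F(\sigma):=\max_{a\in\partial F(\sigma)}\ \kappa\sum_{i=1}^na_i\sigma_i\big(|\sigma|^2-\sigma_i^2\big).
\]
This is non-positive if $\kappa\leq0$. The maximum plays no role if $F$ is differentiable away from $0$, or if $F(\sigma)=\sigma_1+\dots+\sigma_j$.

\begin{theorem}\label{main}
Let $(\X,\sfd,\mm)$ be $\RCD(K,N)$ with $2\leq N<\infty$, let $(\Y,\sfd_\Y)$ be $\CAT(\kappa)$ with $\kappa\in\R$, and let $U\subset\X$ be open. Let $u:U\to\Y$ be locally Lipschitz and harmonic. Then for every symmetric norm $F$ the function $g:=F(\sigma)$ is in $W^{1,2}_{loc}(U)$ and
\begin{equation}\label{eq:main}
\Delta g\geq\frac{|\d g|^2}{(N-1)\,g}+Kg-\cR_F(\sigma)\qquad\text{on }U
\end{equation}
in the sense of distributions, the quotient being $0$ where $g=0$.
\end{theorem}

We add a few remarks on the statement.
\begin{itemize}
\item[-] The Lipschitz assumption is automatic for $\kappa\leq0$ by \cite{Gi,MS}. For $\kappa>0$ it holds by \cite{Ge} if the image lies in a small ball, and hence if $u$ is continuous.

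\item[-] Taking $F(\sigma)=\sigma_1$ and multiplying by $g$ gives the following form of \eqref{ZZZ}:
\[
\tfrac12\Delta|\d u|^2\geq\tfrac N{N-1}\big|\d|\d u|\big|^2+K|\d u|^2-\kappa|\d u|^2(\sigma_2^2+\dots+\sigma_n^2).
\]
Taking $F(\sigma)=|\sigma|$ gives
\[
\tfrac12\Delta|\d u|_\HS^2\geq\tfrac N{N-1}\big|\d|\d u|_\HS\big|^2+K|\d u|_\HS^2-\kappa\sum_{i\neq j}\sigma_i^2\sigma_j^2.
\]
The introduction of \cite{Gi} asks how \eqref{ZZZ} is related to the Eells--Sampson inequality: they are two members of the family \eqref{eq:main}. The norms $\sigma_1+\dots+\sigma_j$ show in addition that every $\sigma_j$ is in $W^{1,2}_{loc}(U)$.

\item[-] If $K\geq0\geq\kappa$, the chain rule shows that $g^{\frac{N-2}{N-1}}$ is subharmonic for $N>2$, and that $\log(g+c)$ is subharmonic for $N=2$ and every $c>0$. This is the Stein--Weiss exponent \cite{SW}. For the operator norm, \cite{Gi} and \cite{MS} give the exponents $2$ and $1$ respectively.

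\item[-] The inequality is optimal. Let $\X$ be an interval with the measure $\varrho^{N-1}\d t$, where $\varrho''=-\frac K{N-1}\varrho$, and let $u$ run along a geodesic with speed $\varrho^{1-N}$. Then
\[
\Delta g=Kg+(N-1)g\,\varrho'^2/\varrho^2,
\]
which is equality in \eqref{eq:main}, for any $K$ and any real $N\geq2$. For every $F$, equality also holds for the fundamental solution of the Laplacian on $\R^n$, with $N=n$. It holds as well for the identity of the $n$-dimensional space form of curvature $\kappa$, with $K=(n-1)\kappa$.
\end{itemize}

The exact curvature term has the following consequences, which extend the Schwarz lemma of \cite{Sh} and the gap theorem of \cite{Se}. They are sharp for the identity of hyperbolic space and of the sphere respectively.

\begin{corollary}\label{cor}
In Theorem \ref{main}, let $U=\X$.
\begin{itemize}
\item[i)] If $\kappa<0$ and $\sigma_1^2\leq\beta^2(\sigma_2^2+\dots+\sigma_n^2)$ a.e.\ for some $\beta>0$, then $\Lip(u)\leq\beta\sqrt{K^-/|\kappa|}$.
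\item[ii)] If $K,\kappa>0$ and $\sigma_2^2+\dots+\sigma_n^2<K/\kappa$ a.e., then $u$ is constant.
\end{itemize}
\end{corollary}

\begin{proof}
Take $g=\sigma_1$. In (ii) the space is compact, and testing \eqref{eq:main} with $1$ gives $g=0$.

In (i) we have $\Delta g\geq Kg+cg^3$ with $c:=|\kappa|/\beta^2$. The right hand side is at least $c\varphi^3$ where $\varphi:=(g-\sqrt{K^-/c})^+$ is positive. Fix $\bar x$ and $j\geq3$, let $\eta:=(1-j^{-1}\sfd(\cdot,B_j(\bar x)))^+$, and test with $\eta^{2j}\varphi^{2j-3}$. Young's inequality gives
\[
c\int(\eta\varphi)^{2j}\,\d\mm\leq\frac{j^2}{2j-3}\int|\d\eta|^2(\eta\varphi)^{2j-2}\,\d\mm\leq\frac2j\int(\eta\varphi)^{2j-2}\,\d\mm.
\]
By H\"older's inequality, $\|\eta\varphi\|_{L^{2j}}^2\leq\frac2{cj}\mm(B_{2j}(\bar x))^{1/j}$. This tends to $0$ because volumes grow at most exponentially. Hence $\varphi=0$, and the Sobolev-to-Lipschitz property concludes.
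\end{proof}

Our proof does not use the Hopf--Lax method of \cite{ZZ,ZZZ,Gi,MS}. It has three steps.

First we approximate $u$ by maps $u_\eps$ whose value at $x$ is the barycenter of $u_\eps$ with respect to the heat kernel at $(\eps,x)$. Schemes of this kind are due to Jost \cite{Jo} and Sturm \cite{St}. We prove strong convergence of the differentials and a uniform interior gradient bound, by discrete versions of arguments of J\"ager--Kaul \cite{JK}, Cheng \cite{Ch} and Choi \cite{Choi}.

Second, at almost every $x$ we build a map $\Phi_x$ from the target to $\R^n$ such that the differential of $u_\eps$ at $x$ is controlled by that of the \emph{linear} heat flow of $\Phi_x\circ u_\eps$. The domination of the heat flow on $1$-forms \cite{Br,Ku} then applies to all norms at once. It gives \eqref{eq:main} without the gradient term, but with a variable lower Ricci bound.

Third, a time change of the source does not affect harmonicity, while it changes the Ricci bound by an explicit amount involving $N$ \cite{HS}. Optimizing over time changes produces the gradient term. That refined Kato constants come from conformal weights is known in the smooth setting \cite{CGH}.

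We do not construct a Hessian of $u$, so a Bochner inequality with the full term $|\nabla\d u|^2$ is beyond this paper. For $\kappa>0$ we say nothing across the singular set of a discontinuous minimizer.

\section{Preliminaries}

\subsection{$\RCD$ spaces and their heat flow}
Throughout, $(\X,\sfd,\mm)$ is $\RCD(K,N)$ with $N<\infty$, has full support and is not a point. It is proper and geodesic, and $\mm$ has no atoms. We use the calculus recalled in \cite{Gi}. Integrals without a specified measure are taken with respect to $\mm$.

Let $\Test(U)$ be the set of $\eta\in D(\Delta)$ with compact support in $U$ and with $\eta,\Delta\eta$ bounded. These functions are Lipschitz, form an algebra and include cut-off functions \cite{AMS}, and $\Test(\X)$ is dense in $W^{1,2}(\X)$. For $f,g\in L^1_{loc}(U)$, the inequality $\Delta g\geq f$ means that $\int g\Delta\eta\geq\int f\eta$ for all non-negative $\eta\in\Test(U)$. This is a local property.

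Let $\h_t$ be the heat flow and $p_t(x,y)$ its kernel, which is symmetric and continuous. The Gaussian bounds \cite{JLZ} give
\begin{equation}\label{mom}
\int\sfd^j(x,y)\,p_t(x,y)\,\d\mm(y)\leq C_j\,t^{j/2}\qquad\forall x\in\X,\ t\leq1,\ j\in\mathbb N.
\end{equation}
In particular the mass at a fixed positive distance from $x$ is $O(t^j)$ for every $j$. We call such contributions \emph{tails}. For $f$ bounded and $t\leq1$ we have the reverse Poincar\'e inequality \cite{AGS}
\begin{equation}\label{rp}
{\rm lip}(\h_tf)^2\leq\frac{1+Ct}{2t}\,\h_t(f^2).
\end{equation}
It implies that
\begin{equation}\label{bp}
f_j\to f\text{ boundedly and a.e.}\quad\Rightarrow\quad\Lip\big(\h_t(f_j-f)|_{B}\big)\to0\ \text{ for every ball }B.
\end{equation}
For $\varphi\in L^2(\X)$ put
\[
\cE_t(\varphi):=\int\varphi(\varphi-\h_t\varphi)=\frac12\iint(\varphi(x)-\varphi(y))^2p_t(x,y).
\]
By the spectral theorem $t^{-1}\cE_t(\varphi)$ is non-increasing in $t$, and it is bounded if and only if $\varphi\in W^{1,2}(\X)$.

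Let $k$ be a bounded Borel function. The condition $\BE(k,\infty)$ requires that
\[
\tfrac12\int|\d f|^2\Delta\varphi-\int\varphi\,\d f\cdot\d\Delta f\geq\int k\varphi|\d f|^2
\]
for $f,\varphi\in D(\Delta)$ with $\Delta f\in W^{1,2}(\X)$, $\varphi\geq0$ and $\varphi,\Delta\varphi$ bounded. It holds for $k=K$. Let $\h^k_t$ be the semigroup generated by $\Delta-k$. Its kernel $p^k_t$ is symmetric and $e^{-Ct}p_t\leq p^k_t\leq e^{Ct}p_t$. We use the following two results.

\begin{theorem}[{\cite[Theorem 8.41]{Br}, \cite[Theorem 1.2]{Ku}}]\label{HSU}
Assume $\BE(k,\infty)$ with $k$ bounded. The heat flow $H_t$ on $L^2(T^*\X)$, which is linear and satisfies $H_t\d f=\d\h_tf$, obeys $|H_t\omega|\leq\h^k_t|\omega|$ a.e.\ for every $\omega\in L^2(T^*\X)$.
\end{theorem}

\begin{theorem}[\cite{HS}]\label{TC}
Let $N\geq2$ and $w\in\Test(\X)$. Let $\sfd'$ be the length distance with weight $e^w$ and let $\mm':=e^{2w}\mm$. Then $(\X,\sfd',\mm')$ is $\RCD(K',N+1)$ for some $K'\in\R$. It has $|\d f|'=e^{-w}|\d f|$ and $\Delta'=e^{-2w}\Delta$, and it satisfies $\BE(k',\infty)$ with
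\[
k':=e^{-2w}\big(K-(N-2)|\d w|^2-\Delta w\big).
\]
\end{theorem}

The cotangent module has constant dimension $n$ \cite{BS}. Fix a Borel orthonormal frame $\vartheta^1,\dots,\vartheta^n$, so that $n$-tuples of $1$-forms become fields of $n\times n$ matrices. For a matrix $A$, let $F(A)$ be the value of the symmetric norm $F$ on its singular values. By von Neumann's theorem this is a norm. It satisfies $F(AM),F(MA)\leq\|M\|_{op}F(A)$, and therefore $F(A)\leq F(A')$ whenever $|A\xi|\leq|A'\xi|$ for all $\xi$.

\begin{lemma}\label{matrix}
Assume $\BE(k,\infty)$. Then $F(\d\h_tf)\leq\h^k_t(F(\d f))$ a.e.\ for every $f\in W^{1,2}(\X;\R^n)$.
\end{lemma}

\begin{proof}
We show that $F(H_t\Omega)\leq\h_t^kF(\Omega)$ for every $n$-tuple $\Omega$ of $L^2$ forms. By density we may assume $\Omega=\sum_j1_{E_j}A_j\vartheta$, a finite sum with $E_j$ bounded and disjoint and $A_j$ constant matrices. Then $H_t\Omega=\sum_jA_jM_j$ with $M_j:=H_t(1_{E_j}\vartheta)$. Theorem \ref{HSU} applied to $1_{E_j}\,a\cdot\vartheta$, $a\in\mathbb Q^n$, gives $\|M_j\|_{op}\leq\h_t^k1_{E_j}$. Hence $F(H_t\Omega)\leq\sum_jF(A_j)\h_t^k1_{E_j}$.
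\end{proof}

\subsection{$\CAT(\kappa)$ spaces}\label{cat}
We refer to \cite{BH}; all targets are complete. Inequality \eqref{eq:main} is invariant under rescaling of $\Y$, so we assume $\kappa\in\{-1,0,1\}$. Writing $d=\sfd_\Y(p,q)$, we put
\[
\mu(p,q):=\cosh d-1,\quad\tfrac12d^2,\quad1-\cos d\qquad\text{for }\kappa=-1,\ 0,\ 1\text{ respectively},
\]
and $\delta(p,q):=\sqrt{2\mu(p,q)}$.

Let $\Y_0$ be a closed, convex, separable subset of a ball $\bar B_r(o)$, with $o\in\Y_0$. The radius $r\leq\frac1{10}$ is a small universal constant, chosen in Section \ref{se:discrete}. On $\Y_0$ the function $\mu$ is $1$-Lipschitz in each variable and $\frac14\sfd_\Y^2\leq\mu\leq\sfd_\Y^2$. We write $[p,q]_a$, $a\in[0,1]$, for the geodesic from $p$ to $q$.

\begin{lemma}\label{geo}
The following holds in $\Y_0$.
\begin{itemize}
\item[i)] For a Borel probability measure $\nu$, the function $G:=\int\mu(\cdot,z)\,\d\nu(z)$ has a unique minimizer $b$, called the barycenter of $\nu$, and
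\begin{equation}\label{var}
G(q)\geq G(b)+(1-\kappa G(b))\,\mu(b,q)\qquad\forall q\in\Y_0.
\end{equation}
\item[ii)] The quantity $Q:=\mu(p,z)+\mu(q,z')-\mu(q,z)-\mu(p,z')$ satisfies
\begin{align}
Q&\leq\delta(p,q)\,\delta(z,z')\big(1+\mu(q,z)+\mu(p,z')\big),\label{4a}\\
Q&\leq\delta(p,q)\Big(2\mu(z,z')-\kappa\big(\mu(p,z)-\mu(p,z')\big)^2+C\sfd_\Y(p,q)\Big)^{1/2}.\label{4b}
\end{align}
\item[iii)] If $\{p,q,p',q'\}$ has diameter $D$, then
\[
\sfd_\Y([p,q]_a,[p',q']_{a'})\leq(1+CD^2)\big((1-a)\sfd_\Y(p,p')+a\,\sfd_\Y(q,q')\big)+|a-a'|D.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) The $\CAT(\kappa)$ condition says that $f:=\mu(\gamma_t,z)$ satisfies $f''+\kappa f\geq1$ along unit speed geodesics. So does $G$, which is therefore uniformly convex and has a unique minimizer. Along the geodesic from $b$ to $q$ its initial derivative is non-negative, and comparison with the solution of $f''+\kappa f=1$ gives \eqref{var}.

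(ii) By \cite[II.1.11]{BH} there is a quadrilateral $\bar p\bar q\bar z\bar z'$ in the model plane with the same sides as $pqzz'$ and with diagonals that are not shorter. For $\kappa=\pm1$, realize the model plane in the quadric $\{\la x,x\ra=\kappa\}$ of Euclidean or Minkowski $3$-space, so that $\la x,y\ra=\kappa-\mu(x,y)$. In all three cases $Q\leq\la\bar q-\bar p,\bar z-\bar z'\ra$, which settles $\kappa=0$.

Let $\kappa=\pm1$ and let $m,m'$ be the midpoints of $\bar p\bar q$ and $\bar z\bar z'$. The vector $\bar q-\bar p$ lies in the Euclidean plane $m^\perp$. Hence $Q\leq\delta(p,q)\ell$, where
\[
\ell^2=2\mu(z,z')-\kappa\la m,\bar z-\bar z'\ra^2
\]
is the squared length of the projection of $\bar z-\bar z'$ on $m^\perp$. Since $\la m,\bar z-\bar z'\ra=\mu(p,z')-\mu(p,z)+O(\sfd_\Y(p,q))$, we get \eqref{4b}. For $\kappa=1$ we also get \eqref{4a}. For $\kappa=-1$, let $s$ be the distance between $m$ and $m'$. As $\bar z-\bar z'$ is tangent at $m'$, we have $|\la m,\bar z-\bar z'\ra|\leq\delta(z,z')\sinh s$, so $\ell\leq\delta(z,z')\cosh s$. Finally $\cosh s\leq1+\mu(q,z)+\mu(p,z')$ by convexity of the distance.

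(iii) Apply triangle comparison to $pqq'$ and to $q'pp'$.
\end{proof}

\subsection{Lipschitz maps and their differentials}
Up to a null set, $\X$ is covered by countably many Borel sets $E$ with bi-Lipschitz charts $\zeta:E\to\R^n$ that send $\mm|_E$ to a measure equivalent to the Lebesgue measure on $\zeta(E)$. The charts identify the tangent module with a field of $n$-dimensional Euclidean spaces. See \cite{GT} and the references there.

We say that $y_j\to x$ \emph{with velocity} $\xi$ if $y_j\in E$ and $(\zeta(y_j)-\zeta(x))/t_j\to\xi$ for some $t_j\downarrow0$. By the density theorem, at a.e.\ $x$ every velocity occurs, for any given $(t_j)$. Let $f:\X\to\R$ and $v:\X\to\Y_0$ be Lipschitz. By the theorems of Rademacher and Kirchheim \cite{Ki,AK}, at a.e.\ $x$ and for all sequences $y_j,y_j'$ with velocities $\xi,\xi'$,
\[
\frac{f(y_j)-f(x)}{t_j}\to\d f(\xi),\qquad\frac{\sfd_\Y(v(y_j),v(y'_j))}{t_j}\to|\d v(\xi-\xi')|.
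\]
Here $|\d v(\xi)|=\sup_z|\d(\sfd_\Y(z,v))(\xi)|$, with $z$ ranging in a countable dense set.

Applying \eqref{4a} to the images of the vertices of a small parallelogram gives
\[
|\d v(\xi+\xi')|^2+|\d v(\xi-\xi')|^2\leq2|\d v(\xi)|^2+2|\d v(\xi')|^2,
\]
which forces the parallelogram identity. So, in our orthonormal frame, $|\d v(\xi)|=|T^v_x\xi|$ for a unique symmetric matrix $T^v_x\geq0$. Its eigenvalues are the \emph{singular values} of $\d v$. The energy $E(v):=\int|\d v|_\HS^2$ is $n+2$ times the Korevaar--Schoen energy \cite{GT}.

A locally Lipschitz map $u:U\to\Y$ is \emph{harmonic} if every point has a neighbourhood $O$ on which $u$ minimizes the energy among Lipschitz maps that agree with $u$ outside a compact subset of $O$. The harmonic maps of \cite{Gi,MS} have this property.

For a Borel map $v:\X\to\Y_0$ put
\[
V_\eps(v)(x):=\int\mu(v(x),v(y))\,p_\eps(x,y)\,\d\mm(y).
\]

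\begin{lemma}\label{conv}
Let $v,v_j:\X\to\Y_0$ be Lipschitz and equal to $o$ outside a fixed compact set.
\begin{itemize}
\item[i)] $\eps^{-1}V_\eps(v)\to|\d v|_\HS^2$ in $L^1(\X)$ as $\eps\downarrow0$.
\item[ii)] If $v_j\to v$ in $L^2$ and $\limsup_jE(v_j)\leq E(v)$, then $T^{v_j}\to T^v$ in $L^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Compare \cite[Proposition 6.4]{Gi}. For $f\in W^{1,2}(\X)$ we have
\[
(2\eps)^{-1}\h_\eps\big((f-f(x))^2\big)(x)\to|\d f|^2(x)\qquad\text{in }L^1.
\]
This is a direct computation for $f\in\Test(\X)$, and it extends by density. Extend a chart $\zeta$, defined on a bounded set $E$, to a compactly supported Lipschitz map. Since $\mm$ is locally doubling, at a.e.\ $x\in E$ we have
\[
2\mu(v(x),v(y))=|\d v(\zeta(y)-\zeta(x))|^2+o(\sfd^2(x,y))\qquad\text{as }y\to x\text{ in }\X.
\]
By polarization and \eqref{mom} we get convergence in measure on $E$. The functions $\eps^{-1}V_\eps(v)$ are uniformly bounded, and outside a compact set their integral is a tail. So the convergence holds in $L^1$.

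(ii) Let $\xi_1,\dots,\xi_n$ be an orthonormal basis of $\R^n$. For each $z$, $\d(\sfd_\Y(z,v_j))$ converges weakly to $\d(\sfd_\Y(z,v))$. Hence every weak $L^2$ limit of $|T^{v_j}\xi_i|$ is at least $|T^v\xi_i|$. Summing the squared norms over $i$ and using the assumption, we get $|T^{v_j}\xi_i|\to|T^v\xi_i|$ in $L^2$. By polarization $(T^{v_j})^2\to(T^v)^2$ in $L^1$, and the matrix square root is $\frac12$-H\"older.
\end{proof}

\section{Barycenters along the heat flow}

In this section we assume $\BE(k,\infty)$ with $k$ bounded, and $\eps>0$ is small. From now on $C_0$ denotes universal constants, independent also of $r$, while $C$ may depend on everything except $\eps$.

\begin{lemma}[Linearization]\label{lin}
Let $b:\X\to\Y_0$ be Lipschitz and $T:=T^b$. For a.e.\ $x$ there is a unique map $\Phi_x$ from $\Y_0$ to the range of $T_x$ such that
\begin{equation}\label{Phi1}
\d\big(\mu(z,b)\big)_x(\xi)=-\la T_x\xi,\Phi_x(z)\ra\qquad\forall z,\ \xi.
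\end{equation}
With $p:=b(x)$, the map $\Phi:=\Phi_x$ satisfies
\begin{equation}\label{Phi2}
\Phi(p)=0,\qquad|\Phi(z)-\Phi(z')|^2+\kappa\big(\mu(p,z)-\mu(p,z')\big)^2\leq2\mu(z,z')\quad\forall z,z'.
\end{equation}
\end{lemma}

\begin{proof}
Let $y_j\to x$ with velocity $\xi$. By \eqref{4a} the functions $z\mapsto t_j^{-1}(\mu(p,z)-\mu(b(y_j),z))$ are equi-Lipschitz. For a.e.\ $x$ they converge on a countable dense set, hence everywhere, to a function $\psi_\xi$ that is linear in $\xi$ and vanishes at $p$. By \eqref{4b} with $q=b(y_j)$,
\[
\psi_\xi(z)-\psi_\xi(z')\leq|T_x\xi|\Big(2\mu(z,z')-\kappa\big(\mu(p,z)-\mu(p,z')\big)^2\Big)^{1/2}.
\]
Taking $z'=p$ shows that $\psi_\xi(z)=\la T_x\xi,\Phi(z)\ra$ for a unique $\Phi(z)$ in the range of $T_x$. Taking the supremum over $|T_x\xi|\leq1$ gives \eqref{Phi2}.
\end{proof}

In particular $|\Phi_x(z)|^2\leq2\mu-\kappa\mu^2$, where $\mu=\mu(b(x),z)$. We can therefore define
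\begin{equation}\label{S}
S_x(z):=\big(I-\kappa\,\Phi_x(z)\otimes\Phi_x(z)\big)^{1/2},\qquad\text{and}\qquad\|S_x(z)\|_{op}\leq1+\mu(b(x),z).
\end{equation}

\begin{proposition}\label{bar}
Let $u:\X\to\Y_0$ be Borel and equal to $o$ outside a compact set. Let $b(x)$ be the barycenter of $u_*(p_\eps(x,\cdot)\mm)$, and put
\[
e(x):=\eps^{-1}\h_\eps\big(\mu(b(x),u)\big)(x),\qquad\varrho:=1-\kappa\eps e.
\]
Then $\Lip(b)\leq C\eps^{-1/2}$. With $T,\Phi,S$ associated to $b$, put
\[
L_x:=\d\big(\h_\eps(\Phi_x\circ u)\big)_x,\qquad\Sigma_x:=\frac1{2\eps}\h_\eps\big((\Phi_x\circ u)\otimes(\Phi_x\circ u)\big)(x).
\]
Then, for a.e.\ $x$,
\begin{gather}
\varrho|T\xi|^2\leq\la T\xi,L\xi\ra\quad\forall\xi,\qquad LL^{\sf t}\leq(1+C\eps)\Sigma,\label{b1}\\
|\d b|_\HS^2\leq C_0e,\qquad|\d b|_\HS^2\leq\frac{1+C\eps}\eps V_\eps(u)+\frac{C_0}\eps\h_\eps\big(\mu(u(x),u)^2\big)(x),\label{b2}\\
\varrho(x)F(T_x)\leq\int F\big(S_y(b(x))T_y\big)\,p^k_\eps(x,y)\,\d\mm(y)+C\Big(\frac{\h_\eps1_{\{u\neq b\}}(x)}\eps\Big)^{1/2}.\label{b3}
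\end{gather}
\end{proposition}

\begin{proof}
Put $G_x(q):=\h_\eps(\mu(q,u))(x)$. Adding the inequalities \eqref{var} for $G_x$ and $G_y$ gives
\begin{equation}\label{two}
(\varrho(x)+\varrho(y))\,\mu(b(x),b(y))\leq\h_\eps f(y)-\h_\eps f(x),\qquad f:=\mu(b(x),u)-\mu(b(y),u).
\end{equation}
Since $\varrho\geq\frac12$ and $|f|\leq\sfd_\Y(b(x),b(y))$, the Lipschitz bound follows from \eqref{rp}. In particular $\varrho$ is continuous.

By \eqref{bp} and separability, there is a single set of full measure on which $\h_\eps f$ is differentiable, with $|\d\h_\eps f|^2$ bounded as in \eqref{rp}, for \emph{all} bounded Borel $f$. Let $x$ be such a point and let $y_j\to x$ with velocity $\xi$. In \eqref{two} with $y=y_j$, the functions $f/t_j$ converge boundedly to $\la T_x\xi,\Phi_x\circ u\ra$. Dividing by $t_j^2$ and using \eqref{bp} gives the first inequality in \eqref{b1}. The second is \eqref{rp} for the functions $\la a,\Phi_x\circ u\ra$, $a\in\R^n$.

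Write $\mu:=\mu(b(x),u)$. By \eqref{b1},
\[
\varrho^2|\d b|_\HS^2\leq|L|_\HS^2\leq(1+C\eps)\,{\rm tr}\,\Sigma\leq(1+C\eps)\big(e+\eps^{-1}\h_\eps(\mu^2)(x)\big).
\]
This gives the first bound in \eqref{b2}. For the second, use $\varrho^{-2}\leq1+C_0\eps e$, Jensen's inequality $(\eps e)^2\leq\h_\eps(\mu^2)(x)$, and $\eps e\leq V_\eps(u)$. We may replace $b(x)$ by $u(x)$ in $\h_\eps(\mu^2)$, at the cost of a universal factor, because \eqref{var} gives
\begin{equation}\label{close}
\mu(u(x),b(x))\leq2V_\eps(u)(x).
\end{equation}

We turn to \eqref{b3}. Let $(p,\Phi)$ be any pair, with $p\in\Y_0$ and $\Phi:\Y_0\to\R^n$, that satisfies \eqref{Phi2}. By \eqref{b2} and \eqref{close}, $\Phi\circ b-\Phi(o)\in W^{1,2}(\X;\R^n)$. Differentiating \eqref{Phi2} along $b$ and using \eqref{Phi1} at $y$, we get for a.e.\ $y$ and all $\xi$
\[
|\d(\Phi\circ b)_y(\xi)|^2\leq|T_y\xi|^2-\kappa\la T_y\xi,\Phi_y(p)\ra^2=|S_y(p)T_y\xi|^2.
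\]
So Lemma \ref{matrix} gives, for a.e.\ $x$,
\[
F\big(\d\h_\eps(\Phi\circ b)_x\big)\leq\int F(S_y(p)T_y)\,p_\eps^k(x,y)\,\d\mm(y).
\]
The set of pairs $(p,\Phi)$ is separable and metrizable for pointwise convergence, and both sides are continuous in the pair, the left one by \eqref{bp}. Hence the exceptional set of points $x$ can be chosen independent of the pair, and we may take $(p,\Phi)=(b(x),\Phi_x)$. By \eqref{rp}, replacing $\Phi\circ b$ with $\Phi\circ u$ costs at most the last term in \eqref{b3}. Finally \eqref{b1} gives $\varrho|T\xi|\leq|L\xi|$ for all $\xi$, so $\varrho F(T)\leq F(L)$.
\end{proof}

\section{A discrete Dirichlet problem}\label{se:discrete}

The standing assumptions of this section are the following.
\begin{itemize}
\item[-] $v:\X\to\Y_0$ is Lipschitz and equal to $o$ outside a compact set.
\item[-] $O\subset\X$ is bounded and open, and $E(v)\leq E(w)$ for every Lipschitz $w:\X\to\Y_0$ equal to $v$ outside a compact subset of $O$.
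\item[-] $A\geq1$ is such that $V_\eps(v)\leq A\eps$ for all $\eps\leq1$, and $t:=\frac1{8A}$.
\item[-] $B\subset\subset O$ is an open ball so small that $\mm(B)\sup_{B\times B}p_t\leq\frac12$, and $\eps\in(0,t)$ is small.
\end{itemize}
For $\varphi\in L^2(\X)$ vanishing outside $B$, the choice of $B$ gives $\int\varphi\,\h_t\varphi\leq\frac12\int\varphi^2$. Therefore
\begin{equation}\label{poinc}
\int\varphi^2\leq2\cE_t(\varphi)\leq\frac{\cE_\eps(\varphi)}{4A\eps}.
\end{equation}
Let $\mathcal A$ be the set of Borel maps $\X\to\Y_0$ equal to $v$ outside $B$. For $u\in\mathcal A$, let $b_u$ be the map given by Proposition \ref{bar}, and put
\[
J(u):=\int V_\eps(u),\qquad\omega(u):=\int_B\sfd_\Y(u,b_u),\qquad\theta_u:=2r^2-\mu(o,u)\in[r^2,2r^2].
\]

\subsection{Existence and stability}
For $\kappa>0$ the functional $J$ need not be convex. The next lemma replaces convexity.

\begin{lemma}\label{stab}
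Let $u,u'\in\mathcal A$ and $\delta:=\delta(u,u')$. Let $\varphi$ be Borel, with $|\varphi|\leq1$ and $\varphi=0$ outside $B$. Then
\begin{align}
\theta_u-\h_\eps\theta_u&\geq\tfrac12V_\eps(u)-C\sfd_\Y(u,b_u),\label{super}\\
\int\varphi^2V_\eps(u)&\leq4r^2\cE_\eps(\varphi)+C\omega(u),\label{hardy}\\
J(u')-J(u)&\geq\cE_\eps(\delta)-\int\delta^2\big(2V_\eps(u)+V_\eps(u')\big)-C\omega(u).\label{stability}
\end{align}
\end{lemma}

\begin{proof}
Let $G_x(q):=\h_\eps(\mu(q,u))(x)$ and $V:=V_\eps(u)$, so that $V(x)=G_x(u(x))$. Since $\mu$ and $G_x$ are Lipschitz, \eqref{var} gives
\begin{equation}\label{almost}
G_x(q)\geq V(x)+(1-\kappa V(x))\,\mu(u(x),q)-C\sfd_\Y(u(x),b_u(x)).
\end{equation}
The choice $q=o$ gives \eqref{super}. For $\theta:=\theta_u$, integrate the inequality
\[
2\varphi(x)\varphi(y)\leq\varphi^2(x)\frac{\theta(y)}{\theta(x)}+\varphi^2(y)\frac{\theta(x)}{\theta(y)}
\]
against $p_\eps$. We get $\cE_\eps(\varphi)\geq\int\varphi^2(\theta-\h_\eps\theta)/\theta$, and \eqref{hardy} follows.

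Now let $p=u(x)$, $p'=u(y)$, $q=u'(x)$, $q'=u'(y)$. By \eqref{4a},
\begin{align*}
\mu(q,q')-\mu(p,p')\geq{}&\big(\mu(q,p')-\mu(p,p')\big)+\big(\mu(p,q')-\mu(p,p')\big)\\
&-\delta(x)\delta(y)\big(1+\mu(p,p')+\mu(q,q')\big).
\end{align*}
Integrate against $p_\eps(x,y)$. The first two brackets contribute $2\int_B(G_x(u'(x))-V(x))\,\d\mm(x)$, which by \eqref{almost} is at least $\int(1-V)\delta^2-C\omega(u)$. By symmetry, the last term contributes at least $-\int\delta\,\h_\eps\delta-\int\delta^2(V+V_\eps(u'))$. This proves \eqref{stability}.
\end{proof}

\begin{proposition}\label{exist}
If $r$ is small enough, $J$ has a minimizer $u_\eps$ in $\mathcal A$. It coincides on $B$ with $b_\eps:=b_{u_\eps}$, and $\delta_\eps:=\delta(u_\eps,v)$ satisfies
\begin{equation}\label{gap}
J(v)-J(u_\eps)\geq\tfrac12\cE_\eps(\delta_\eps).
\end{equation}
\end{proposition}

\begin{proof}
Let $u\in\mathcal A$ and let $G_x$ be as above. By \eqref{var}, $D(x):=G_x(u(x))-G_x(b_u(x))$ is at least $\frac12\mu(u,b_u)(x)$. Replacing $u$ with $b_u$ on a Borel set $E\subset B$ changes $J$ by at most $-2\int_ED+C_\eps\mm(E)^2$, because $p_\eps$ is bounded on $B\times B$. Summing over a partition of $B$ into $j$ sets of equal measure, we get
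\[
2\int_BD\leq j\big(J(u)-\inf J\big)+C_\eps/j\qquad\forall j\geq1.
\]
So $\omega(u_i)\to0$ along any minimizing sequence $(u_i)$, and $\omega$ vanishes at minimizers.

By \eqref{stability} and \eqref{hardy}, $(1-12r^2)\,\cE_\eps(\delta(u_i,u_l))\to0$ as $i,l\to\infty$. By \eqref{poinc} the sequence is Cauchy in $L^2(B;\Y_0)$. Its limit $u_\eps$ is a minimizer, and we modify it on a null set so that $u_\eps=b_\eps$ on $B$. Finally, apply \eqref{stability} to $u=u_\eps$ and $u'=v$. By \eqref{hardy} and \eqref{poinc} its right hand side is at least $(1-8r^2-\frac14)\cE_\eps(\delta_\eps)$.
\end{proof}

From now on $T_\eps$, $e_\eps$, $\varrho_\eps$, $L_\eps$, $\Sigma_\eps$ are the objects of Proposition \ref{bar} for $u=u_\eps$. Since $J(u_\eps)\leq J(v)\leq C\eps$, the first bound in \eqref{b2} shows that $T_\eps$ is bounded in $L^2(\X)$.

\subsection{Strong convergence}

\begin{proposition}\label{strong}
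If $r$ is small enough, then $T_\eps\to T^v$ in $L^2(B)$ and $e_\eps\to|\d v|_\HS^2$ in $L^1(B)$ as $\eps\downarrow0$.
\end{proposition}

\begin{proof}
Put $a_\eps:=\eps^{-1}V_\eps(u_\eps)$, which equals $e_\eps$ on $B$, and let $R_\eps$ be the last term in \eqref{b2}. Write $\mu_u:=\mu(u_\eps(x),u_\eps(y))$ and $\mu_v:=\mu(v(x),v(y))$. The triangle inequality gives $\mu_u\leq C_0(\mu_v+\delta_\eps^2(x)+\delta_\eps^2(y))$, hence
\[
\mu_u^2\leq C_0\mu_v^2+C_0\mu_u\big(\delta_\eps^2(x)+\delta_\eps^2(y)\big).
\]
By \eqref{mom} and \eqref{hardy} it follows that
\begin{equation}\label{R}
\int R_\eps\leq C\eps+C_0r^2\eps^{-1}\cE_\eps(\delta_\eps).
\end{equation}
This is bounded in $\eps$, by \eqref{gap}.

Let $\chi:\X\to[0,1]$ be Lipschitz, equal to $0$ near $\bar B$ and to $1$ outside a compact subset of $O$. Put $w_\eps:=[b_\eps,v]_\chi$. On $\{\chi>0\}$ we have $u_\eps=v$, and $V_\eps(u_\eps)-V_\eps(v)$ is a tail, both uniformly and in $L^1$. So on this set $\sfd_\Y^2(b_\eps,v)\leq C\eps$ by \eqref{close}, and $a_\eps\to|\d v|_\HS^2$ in $L^1$ by Lemma \ref{conv}. By Lemma \ref{geo}(iii),
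\[
|\d w_\eps|_\HS\leq(1+C\eps)\big((1-\chi)|\d b_\eps|_\HS+\chi|\d v|_\HS\big)+C\sqrt\eps\,|\d\chi|.
\]
Together with \eqref{b2}, this gives
\begin{equation}\label{w}
|\d w_\eps|_\HS^2\leq a_\eps+2R_\eps+s_\eps,\qquad\text{with }s_\eps\to0\text{ in }L^1(\X).
\end{equation}
The map $w_\eps$ is a competitor for $v$. Using \eqref{gap}, \eqref{R} and Lemma \ref{conv}(i), we obtain
\[
E(v)\leq E(w_\eps)\leq\int(a_\eps+2R_\eps)+o(1)\leq E(v)-\big(\tfrac12-C_0r^2\big)\eps^{-1}\cE_\eps(\delta_\eps)+o(1).
\]
For $r$ small this forces $\eps^{-1}\cE_\eps(\delta_\eps)\to0$. Hence $\int R_\eps\to0$, and both $E(w_\eps)$ and $\int a_\eps$ tend to $E(v)$. Moreover $w_\eps\to v$ in $L^2$, by \eqref{poinc} and \eqref{close}. Lemma \ref{conv}(ii) gives $T^{w_\eps}\to T^v$ in $L^2$. Then \eqref{w} and the convergence of the integrals give $a_\eps\to|\d v|_\HS^2$ in $L^1$. Since $w_\eps=b_\eps$ on $B$, the proof is complete.
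\end{proof}

\subsection{An interior gradient bound}

\begin{proposition}\label{grad}
If $r$ is small enough, then for every compact $D\subset B$ there is $C$, independent of $\eps$, such that $|T_\eps|+e_\eps\leq C$ a.e.\ on $D$ and
\[
\sfd_\Y(b_\eps(x),b_\eps(y))+\sfd_\Y(b_\eps(x),u_\eps(y))\leq C\sfd(x,y)\qquad\forall x\in D,\ y\in\X.
\]
\end{proposition}

\begin{proof}
Let $g:=\|T_\eps\|_{op}\leq C\eps^{-1/2}$, $e:=e_\eps$ and $\theta:=\theta_{u_\eps}$. Fix $\eta\in\Test(B)$ with $0\leq\eta\leq1$, and let $M$ be the essential supremum of $\eta g/\theta$. It suffices to bound $M$ independently of $\eps$. Indeed, the distance bounds then follow from the local Sobolev-to-Lipschitz property and the boundedness of $\Y_0$, and the bound on $e$ follows from \eqref{mom}.

We may assume $M\geq1$. Pick $x\in B$ at which \eqref{b2} and \eqref{b3} hold and $\eta g/\theta\geq(1-\eps)M$, and put $s:=\eta(x)$. If $s\leq\sqrt\eps$, then $M\leq C$. So let $s>\sqrt\eps$, and put $\varphi:=(\eta-s)/s$. By \eqref{mom} and the boundedness of $\Delta\eta$,
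\[
|\h_\eps\varphi(x)|\leq C\eps/s,\qquad\h_\eps(\varphi^{2j})(x)\leq C_j(\eps/s^2)^j.
\]
Where $|\varphi|\leq\frac12$ we are inside $B$, and $1/\eta\leq s^{-1}\min\{1-\varphi+2\varphi^2,2\}$. Elsewhere we use $g\leq C\eps^{-1/2}$. This shows that, a.e.\ on $\X$,
\[
g\cdot\big(1+\mu(b_\eps(x),b_\eps)\big)\leq\frac Ms\Big(\theta\,(1-\varphi+2\varphi^2)+4r^2\mu(b_\eps(x),u_\eps)\Big)+C\eps^{-1/2}\varphi^4.
\]
Also $1_{\{u_\eps\neq b_\eps\}}\leq1_{\X\setminus B}\leq\varphi^8$.

Insert these two bounds in \eqref{b3} for the operator norm, using \eqref{S} and $p^k_\eps\leq e^{C\eps}p_\eps$. At the point $x$ we have $\h_\eps\theta\leq\theta-\frac12\eps e$ by \eqref{super}. Since $\h_\eps((\theta-\theta(x))^2)(x)\leq C\eps e(x)$, the Cauchy--Schwarz inequality gives $|\h_\eps(\theta\varphi)|\leq C\eps(1+\sqrt e)/s$ at $x$. The remainders are at most $C\eps^{3/2}s^{-4}\leq CM\eps s^{-3}$. We obtain, at $x$,
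\[
\varrho_\eps\,g\leq\frac Ms\Big(\theta-\big(\tfrac12-4r^2\big)\eps e+\frac{C\eps\sqrt e}s+\frac{C\eps}{s^2}\Big).
\]
By the choice of $x$, the left hand side is at least $\frac Ms(\theta-2r^2\eps e-C\eps)$. Hence
\[
\big(\tfrac12-6r^2\big)e\leq C\sqrt e/s+C/s^2,
\]
and so $e(x)\leq C/s^2$. By \eqref{b2}, $s\,g(x)\leq C$, and therefore $M\leq C$.
\end{proof}

\section{Harmonic maps from $\RCD(K,N)$ to $\CAT(\kappa)$ spaces}

In this section:
\begin{itemize}
\item[-] $\X$ is $\RCD(K,N)$ with $N<\infty$, $U\subset\X$ is open and $\Y$ is $\CAT(\kappa)$;
\item[-] $u:U\to\Y$ is locally Lipschitz and harmonic, and $\sigma$ denotes the singular values of $\d u$;
\item[-] $F$ is a symmetric norm and $g:=F(\sigma)$.
\end{itemize}

\subsection{The inequality under a variable Ricci bound}

\begin{proposition}\label{weak}
Assume $\BE(k,\infty)$ with $k$ bounded. Then $g\in W^{1,2}_{loc}(U)$ and $\Delta g\geq kg-\cR_F(\sigma)$ on $U$.
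\end{proposition}

\begin{proof}
The statement is local. Fix $x_0\in U$ and put $o:=u(x_0)$. Choose a neighbourhood $O\subset\subset U$ of $x_0$ on which $u$ is minimizing, and such that near $\bar O$ the map $u$ is Lipschitz with values in $B_r(o)$. Let $v:=[o,u]_\chi$, where $\chi$ is a Lipschitz cut-off function equal to $1$ on $O$ and supported close to $\bar O$. Let $\Y_0$ be the closed convex hull of $v(\X)$, which is separable. We are then in the setting of Section \ref{se:discrete}, with $B$ a small ball centred at $x_0$.

Put $g_\eps:=F(T_\eps)$. These functions are bounded in $L^2(\X)$ and converge to $g$ in $L^2(B)$. Fix $\eta\in\Test(B)$ with $\eta\geq0$, and a compact neighbourhood $D\subset B$ of its support. By \eqref{b3}, for a.e.\ $x$ in the support of $\eta$,
\begin{equation}\label{start}
(1-\kappa\eps e_\eps(x))\,g_\eps(x)\leq\int F\big(S_y(b_\eps(x))\,T_\eps(y)\big)\,p_\eps^k(x,y)\,\d\mm(y)+C\eps^2.
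\end{equation}
Since $|T_\eps|\leq C\eps^{-1/2}$, the points $y\notin D$ only contribute a tail. For $y\in D$, Proposition \ref{grad} gives $|T_\eps(y)|\leq C$ and $|\Phi_y(b_\eps(x))|\leq C\sfd(x,y)$.

\smallskip\noindent\textbf{Sobolev regularity.} By \eqref{start}, \eqref{S} and \eqref{mom}, we have $g_\eps\leq\h_\eps g_\eps+C\eps$ on the support of $\eta$. Hence
\[
\cE_\eps(\eta g_\eps)=\int\eta^2g_\eps(g_\eps-\h_\eps g_\eps)+\frac12\iint g_\eps(x)g_\eps(y)(\eta(x)-\eta(y))^2p_\eps(x,y)\leq C\eps.
\]
By monotonicity $\cE_s(\eta g_\eps)\leq Cs$ for $s\geq\eps$. Letting $\eps\downarrow0$ shows that $\eta g\in W^{1,2}(\X)$.

\smallskip\noindent\textbf{The matrices $\Sigma_\eps$.} On $D$ we have $\varrho_\eps=1+O(\eps)$ and ${\rm tr}\,\Sigma_\eps\leq e_\eps+O(\eps)$. By \eqref{b1},
\[
|L_\eps-T_\eps|_\HS^2\leq|L_\eps|_\HS^2-(2\varrho_\eps-1)|T_\eps|_\HS^2\leq e_\eps-|T_\eps|_\HS^2+O(\eps).
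\]
This tends to $0$ in $L^1(D)$ by Proposition \ref{strong}. The matrix $(1+C\eps)\Sigma_\eps-L_\eps L_\eps^{\sf t}$ is non-negative. Its trace is at most $e_\eps-|L_\eps|_\HS^2+O(\eps)$, which also tends to $0$ in $L^1(D)$. Therefore
\begin{equation}\label{Sigma}
\Sigma_\eps-T_\eps^2\to0\qquad\text{in }L^1(D).
\end{equation}

\smallskip\noindent\textbf{Smooth norms.} Suppose that $F$, as a function of matrices, is smooth away from $0$. By homogeneity, $DF$ is bounded and
\[
F\big((I-\kappa\,\Phi\otimes\Phi)^{1/2}T\big)=F(T)-\tfrac\kappa2\,DF(T)[(\Phi\otimes\Phi)T]+O(|\Phi|^4|T|),
\]
where the middle term is $0$ if $T=0$.

Insert this in \eqref{start}, multiply by $\eta(x)/\eps$ and integrate in $x$. In the term containing $DF$, we replace $\eta(x)p_\eps^k(x,y)$ with $\eta(y)p_\eps(x,y)$, and $b_\eps(x)$ with $u_\eps(x)$. By \eqref{mom} this costs $O(\sqrt\eps)$. Using the symmetry of the kernels, we arrive at
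\[
\int g_\eps\frac{\h_\eps^k\eta-\eta}\eps+\kappa\int\eta\Big(e_\eps g_\eps-DF(T_\eps)[\Sigma_\eps T_\eps]\Big)\geq-C\sqrt\eps.
\]
The quotient $(\h_\eps^k\eta-\eta)/\eps$ converges in $L^2(\X)$ to $\Delta\eta-k\eta$, which vanishes outside $B$. The function $T\mapsto DF(T)[T^3]$ is continuous, and at $T=T^v$ it equals $\sum_i\partial_iF(\sigma)\sigma_i^3$. So Propositions \ref{strong} and \ref{grad}, together with \eqref{Sigma}, allow us to pass to the limit:
\[
\int g\,(\Delta\eta-k\eta)+\kappa\int\eta\Big(|\sigma|^2F(\sigma)-\sum_i\partial_iF(\sigma)\sigma_i^3\Big)\geq0.
\]
Since $F(\sigma)=\sum_i\partial_iF(\sigma)\sigma_i$, this is the claim.

\smallskip\noindent\textbf{General norms.} Let $F_j(A)$ be the $L^{2j}$ mean of $M\mapsto{\rm tr}(AM^{\sf t})$ over the unit ball of the norm dual to $F$. These are unitarily invariant norms, smooth away from $0$, and they converge to $F$ locally uniformly. All limit points of $\nabla F_j(\sigma)$ lie in $\partial F(\sigma)$, so $\limsup_j\cR_{F_j}(\sigma)\leq\cR_F(\sigma)$. As $\sigma$ is locally bounded, the reverse Fatou lemma concludes the proof.
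\end{proof}

\subsection{Self-improvement by time change}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{weak} with $k=K$ shows that $g\in W^{1,2}_{loc}(U)$ and that the functional
\[
\Lambda(\eta):=\int\big(g\Delta\eta-Kg\eta+\cR_F(\sigma)\eta\big),\qquad\eta\in\Test(U),
\]
is non-negative. It is therefore given by a non-negative Radon measure on $U$, still denoted $\Lambda$.

Let $w\in\Test(\X)$ and consider the space $(\X,\sfd',\mm')$ of Theorem \ref{TC}. It has the same Lipschitz maps and the same test functions as $\X$. The singular values of any Lipschitz map are multiplied by $e^{-w}$, so its energy does not change. Hence $u$ is harmonic on the new space, with singular values $e^{-w}\sigma$.

The function $\cR_F$ is homogeneous of degree $3$. So Proposition \ref{weak}, applied on the new space with $k=k'$, says that for every non-negative $\varphi\in\Test(U)$
\[
\int e^{-w}\Big(g\Delta\varphi-\big(K-(N-2)|\d w|^2-\Delta w\big)g\varphi+\cR_F(\sigma)\varphi\Big)\d\mm\geq0.
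\]
Take $\varphi=e^w\eta$, with $\eta\in\Test(U)$ non-negative. Since
\[
e^{-w}\Delta\varphi=\Delta\eta+2\,\d w\cdot\d\eta+(|\d w|^2+\Delta w)\eta,
\]
the inequality becomes
\[
\Lambda(\eta)+\int g\Big(2\,{\rm div}(\eta\nabla w)+(N-1)|\d w|^2\eta\Big)\geq0.
\]
We can integrate by parts because $g\in W^{1,2}_{loc}(U)$. This gives, as measures on $U$,
\[
\Lambda\geq\big(2\,\d w\cdot\d g-(N-1)\,g\,|\d w|^2\big)\,\mm\qquad\forall w\in\Test(\X).
\]

Let $w$ range in a countable $\mathbb Q$-linear subspace of $\Test(\X)$ that is dense in $W^{1,2}(\X)$. At a.e.\ point the covectors $\d w$ span the cotangent space, and so are dense in it. Where $g>0$, the supremum over $w$ of the last density is thus $|\d g|^2/((N-1)g)$. The absolutely continuous part of $\Lambda$ has at least this density, and its singular part is non-negative. This is \eqref{eq:main}.
\end{proof}

\end{document}
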